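\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MT}{Theorem \ref{t:main}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}

\title{A compact set whose half is congruent to its third}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $E$ be a non-empty compact metric space. A Borel set $A$ is an $n$th part of $E$ if $E$ is the disjoint union of $n$ sets congruent to $A$. We prove that for all $n,m\geq 2$ there is a compact subset of a Euclidean space with an $n$th part that is also an $m$th part. This answers Problem~2(b) of the Scottish Book, posed by S.~Banach and S.~Ulam. For $n=57$ and $m=114$ we find such a set in the plane, which is the lowest possible dimension. We also construct a compact ultrametric space with a Borel set that is an $n$th part of it for every $n\geq 3$.
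\end{abstract}

\maketitle

\section{Introduction}

One reason to look for a gauge function $h$ with $0<\mathcal{H}^h(E)<\infty$ is that it allows us to compare the Borel subsets of a compact set $E$ so that congruent sets have the same size. R.~Balka and A.~M\'ath\'e \cite{BM} showed that the generic compact subset of a Polish space has such a gauge unless it is finite, while R.~O.~Davies \cite{D} constructed a Cantor set that has none. Whether some consistent notion of size always exists is an older question. In Problem~2 of the Scottish Book \cite{SB}, from 1935, S.~Banach and S.~Ulam asked it in two forms.

Throughout, $E$ is a non-empty compact metric space. We call a Borel set $A$ an \emph{$n$th part} of $E$ if $E$ is the disjoint union of $n$ sets congruent (that is, isometric) to $A$.
\begin{enumerate}[(a)]
\item Does every $E$ carry a finitely additive Borel probability measure giving equal measure to congruent sets?
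\item Can an $n$th part of $E$ be congruent to an $m$th part of $E$ with $n\neq m$?
\end{enumerate}

The published results on (a) are positive. J.~Mycielski \cite{M74} found on every $E$ a Borel probability measure under which congruent open sets have equal measure. Davies and A.~J.~Ostaszewski \cite{DO} answered (a) affirmatively for countable spaces, and C.~Bandt and G.~Baraki \cite{BB} did so for locally homogeneous spaces.

Question (b) asks for a Borel analogue of the paradox of F.~Hausdorff \cite{H}, by which a half of the sphere is congruent to a third of it, apart from a countable set. Mycielski \cite{M55} found a subset of the sphere such that $n$ copies of it partition the sphere for every $n\geq 3$. R.~Dougherty and M.~Foreman \cite{DF,Do} obtained paradoxes whose pieces have the property of Baire. None of these paradoxes can be realized with Borel sets, because of the surface measure. To our knowledge, (b) has remained open. We answer it affirmatively for every pair for which it is not trivially impossible.

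\begin{MT}[Main Theorem]
For all integers $2\leq n<m$ there are a non-empty compact subset $E$ of a Euclidean space and a Borel set that is both an $n$th part and an $m$th part of $E$.
\end{MT}

Here the dimension of the space depends on $n$ and $m$. There is no example with $n=1$, and there is none on the line, see Lemma~\ref{l:obs}. The plane, however, is large enough.

\begin{theorem}\label{t:plane}
There are a non-empty compact set $E\subseteq \R^2$ and a $\sigma$-compact set that is both a $57$th part and a $114$th part of $E$.
\end{theorem}

A union of $k$ disjoint translates of a small similar copy of this $E$ has a $57k$th part that is also a $114k$th part. Together with \cite{BM} and Lemma~\ref{l:obs}, this gives the following.

\begin{corollary}
The compact planar sets that witness a positive answer to \textup{(b)} form a dense but meager set with respect to the Hausdorff metric.
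\end{corollary}

Our last result is a Borel analogue of the theorem of \cite{M55}.

\begin{theorem}\label{t:all}
There are a non-empty compact ultrametric space $E$ and a Borel set that is an $n$th part of $E$ for every integer $n\geq 3$.
\end{theorem}

An example for (b) admits no measure as in (a), but (b) demands much more. The absence of a measure only yields an equidecomposition between different numbers of copies of $E$, with no control on the number or the shapes of the pieces. In (b) all pieces of both partitions must be congruent to one another. We note that a recent preprint of G.~Tomkowicz \cite{T} announces an affirmative answer to (a). Each of our three theorems contradicts that statement; we have not tried to locate the source of the discrepancy.

We use several classical devices, all of which are discussed in \cite{TW}: generic free groups of rotations, K\H{o}nig's theorem on bipartite graphs, and absorbing a set by shifting an orbit. The maps $z\mapsto \omega z+a$ with transcendental $\omega$ come from the Sierpi\'nski--Mazurkiewicz paradox, of which W.~Just \cite{J} found a bounded version.

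In Section~\ref{s:prelim} we collect the tools and reduce (b) to a counting problem. In Section~\ref{s:tower} we build a tower of sets that starts from a circle and converges to a congruent circle, and in Section~\ref{s:main} we use it to prove the Main Theorem. Theorems~\ref{t:plane} and~\ref{t:all} are proved in Sections~\ref{s:plane} and~\ref{s:all}. These two sections depend only on Section~\ref{s:prelim}, and each has its own notation.

\section{Preliminaries}\label{s:prelim}

Let $\N=\{0,1,\dots\}$, and let $\|x\|$ be the distance of $x\in\R/\Z$ from $0$. By a \emph{Borel set} we mean a Borel subset of a compact metric space. A congruence between subsets of compact spaces extends to their closures, so it preserves being Borel. A congruence between subsets of $\R^d$ extends to an isometry of $\R^d$. All partitions are finite and consist of Borel sets.

We need the following three known results.

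\smallskip
\emph{K\H{o}nig's theorem} \cite{K}. If all degrees of a finite bipartite multigraph are at most $n$, then its edges can be colored with $n$ colors so that edges with a common endpoint have different colors.

\emph{Kronecker's theorem} \cite[Section~1.8]{R}. Let $\varphi$ be a homomorphism from an additive subgroup of $\CC$ to $\R/\Z$. On any finite subset of its domain, $\varphi$ can be approximated arbitrarily well by continuous homomorphisms $\chi\colon\CC\to\R/\Z$.

\emph{Sums of continua} \cite{BJJ}. Let $Q_1,Q_2\subseteq\R^2$ be continua such that there are linearly independent vectors $e_i\in Q_i-Q_i$ $(i=1,2)$. Then $Q_1+Q_2$ has non-empty interior.
\smallskip

The obstructions in the next lemma are standard.

\begin{lemma}\label{l:obs}
Assume that $A$ is both an $n$th and an $m$th part of $E$, where $n<m$. Then $n\geq 2$, the set $E$ is infinite, $\mathcal{H}^h(E)\in\{0,\infty\}$ for every gauge function $h$, and $E$ is not congruent to a subset of $\R$.
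\end{lemma}

\begin{proof}
A compact metric space is not congruent to a proper subset of itself, so $n\geq 2$. If $\mu$ is the counting measure or $\mathcal{H}^h$, then $n\mu(A)=\mu(E)=m\mu(A)$, which gives the next two claims. Suppose that $A\subseteq E\subseteq\R$, and fix $a\in A$. Let $B_r$ be the set of images of $a$ under words of length at most $r$ in the $n+m$ isometries involved and their inverses. Then
$$m\,\#(A\cap B_r)\leq \#(E\cap B_{r+1})\leq n\,\#(A\cap B_{r+2}).$$
This is impossible, as finitely generated groups of isometries of $\R$ have polynomial growth.
\end{proof}

\begin{definition}
Let $W$ be the vector space over $\Q$ whose basis consists of the congruence classes $[P]$ of non-empty Borel sets $P$ of diameter at most $2$. Put $[\emptyset]=0$, and put $[\pi]=\sum_{P\in\pi}[P]$ for a partition $\pi$.

The \emph{sum} $\bigoplus_i P_i$ of finitely many such sets is their disjoint union, where points of different summands have distance $\sqrt2$.
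\end{definition}

\begin{remark}\label{r:sum}
A sum of $k$ subsets of the unit sphere of $\R^5$ is congruent to a subset of $\R^{5k}$: place the summands in mutually orthogonal subspaces. A sum of ultrametric spaces of diameter at most $1$ is ultrametric.
\end{remark}

\begin{lemma}\label{l:konig}
Let $K_\alpha$ be finitely many compact spaces and let $A_i$ be finitely many Borel sets, all non-empty and of diameter at most $2$. Assume that each $K_\alpha$ has a partition $\pi_\alpha$ into at most $n$ sets, and that
$$\sum_\alpha[\pi_\alpha]=n\sum_i[A_i].$$
Then $\bigoplus_i A_i$ is an $n$th part of $\bigoplus_\alpha K_\alpha$.
\end{lemma}

\begin{proof}
Distribute the members of the partitions among the indices $i$ so that $i$ receives exactly $n$ sets, all congruent to $A_i$. Regard a member of $\pi_\alpha$ given to $i$ as an edge between $\alpha$ and $i$, and color the edges by K\H{o}nig's theorem. Each color class contains exactly one edge at every $i$ and at most one edge at every $\alpha$. Hence the union of the sets of any given color is congruent to $\bigoplus_i A_i$.
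\end{proof}

\section{The construction of towers}\label{s:tower}

Let $S$ be the unit sphere of $\R^5$. For $x\in\R^5$ let $\delta(x)=(x_3^2+x_4^2+x_5^2)^{1/2}$, and consider the great circle $C=\{x\in S:\delta(x)=0\}$.

\begin{lemma}\label{l:rot}
There are rotations $\beta,\tau_0,\dots,\tau_k\in SO(5)$ and a great circle $C'\subseteq S$ with the following properties.
\begin{enumerate}[(i)]
\item The plane $\R^2\times\{0\}$ is fixed pointwise by $\beta$, and $\tau_0$ acts on it as a rotation of infinite order. In particular, $\beta$ and $\tau_0$ preserve $\delta$.
\item The sphere $S$ is covered by the closed sets $F_0=\{x\in S:|x_2|\geq\delta(x)\}$ and
$$F_i=\{x\in S:\delta(\tau_ix)\leq\delta(x)/2\}\qquad(1\leq i\leq k).$$
\item The rotations $\beta,\tau_0,\dots,\tau_k$ freely generate a free group $\Gamma$. The circles $\gamma C'$ $(\gamma\in\Gamma)$ are pairwise disjoint and disjoint from $C$.
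\end{enumerate}
\end{lemma}

\begin{proof}
Let $SO(3)\subseteq SO(4)\subseteq SO(5)$ act on the last coordinates. By compactness there are non-empty open sets $V_1,\dots,V_k\subseteq SO(4)$ such that for every unit vector $y\in\{0\}\times\R^4$ there is an $i$ with $\delta(\tau y)<1/4$ for all $\tau\in V_i$. Any choice of $\tau_i\in V_i$ gives (ii). Indeed, if $|x_2|<\delta(x)$, then $y=(0,x_2,\dots,x_5)$ satisfies $0<|y|<2\delta(x)$, and $\delta(\tau_ix)=\delta(\tau_iy)$.

We choose $(\beta,\tau_0,\dots,\tau_k)$ in the connected real analytic manifold
$$SO(3)\times\big(SO(2)\times SO(3)\big)\times SO(4)^k.$$
This manifold contains $SO(3)^{k+2}$, and $SO(3)$ contains free groups of every finite rank. By analyticity, a non-trivial reduced word is therefore the identity only on a nowhere dense set of parameters. The generic choice with $\tau_i\in V_i$ $(1\leq i\leq k)$ thus satisfies (i) and (ii) and is free.

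Let $\gamma\in\Gamma\setminus\{1\}$. We claim that $x,y,\gamma x,\gamma y$ are linearly independent for some $x,y\in\R^5$. In a suitable orthonormal basis $f_1,\dots,f_5$, the map $\gamma$ rotates the span of $f_1,f_2$ by an angle $\alpha$ and the span of $f_3,f_4$ by an angle $\alpha'$. As $\gamma$ has infinite order, we may assume $\alpha\notin\pi\Z$. If $\alpha'\notin\pi\Z$, take $x=f_1$ and $y=f_3$. Otherwise take $x=f_1+f_3$ and $y=f_2+f_4$.

So this independence fails only on a proper algebraic set of pairs $(x,y)$. For each $\gamma\in\Gamma$, the same is true of the independence of $\gamma x$, $\gamma y$ and the first two standard basis vectors. Choose $(x,y)$ outside these countably many algebraic sets, and let $C'$ be the great circle in the span of $x$ and $y$.
\end{proof}

We fix these objects. It is important that $k$ does not depend on the parameter $q$ below.

\begin{definition}\label{d:tower}
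Let $q$ be a positive integer. Put $L_0=C'$, and for $t\in\N$ let
$$M_t=\bigcup_{j=0}^{q-1}\beta^jL_t,\qquad L_{t+1}=\bigcup_{i=0}^k\tau_i(F_i\cap M_t).$$
Let $L=\bigcup_tL_t$ and $M=\bigcup_tM_t$. We call $X=C\cup L$ the \emph{$q$-tower}.
\end{definition}

\begin{lemma}\label{l:tower}
The sets $L_t$ and $M_t$ are compact, and the following hold.
\begin{enumerate}[(1)]
\item The sets $C$ and $\beta^jL_t$ $(0\leq j<q,\ t\in\N)$ are pairwise disjoint, and the union defining $L_{t+1}$ is disjoint.
\item If $P_t\subseteq M_t$ is closed for every $t$, then $C\cup\bigcup_tP_t$ is compact. In particular, $X$ is compact.
\item If $P_t$ is a relatively open subset of $L_t$ for every $t$, then $\bigcup_tP_t$ is open in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compactness follows by induction. The set $L_t$ is covered by the circles $\tau_{i_t}\beta^{j_t}\cdots\tau_{i_1}\beta^{j_1}C'$, so (1) follows from Lemma~\ref{l:rot}(iii). Statement (3) follows from (1) and (2) by taking complements.

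For (2) it suffices to show that $\delta$ tends to $0$ uniformly on $L_t$, and hence on $M_t$. Let $\varepsilon>0$. There is a $T$ such that for every $u$ in the closed unit disc of $\R^2\times\{0\}$ one of $u,\tau_0u,\dots,\tau_0^{T-1}u$ has second coordinate of absolute value less than $\varepsilon$.

A point of $L_t$ is obtained from a point of $L_0$ by $t$ steps of the form $x\mapsto\tau_i\beta^jx$, where $\beta^jx\in F_i$. A step with $i=0$ preserves $\delta$, and any other step at least halves it. Suppose that $\delta\geq\varepsilon$ at the final point, and hence at all earlier points. A step with $i=0$ then requires $|x_2|\geq\varepsilon$, so there are no $T$ consecutive such steps. Thus $\varepsilon\leq 2^{-\lfloor t/T\rfloor}$, which fails for large $t$.
\end{proof}

\section{The Main Theorem}\label{s:main}

\begin{theorem}[Main Theorem]\label{t:main}
For all integers $2\leq n<m$ there are a non-empty compact subset $E$ of a Euclidean space and a Borel set that is both an $n$th part and an $m$th part of $E$.
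\end{theorem}

Fix $2\leq n<m$, and put
$$\lambda=\frac mn>1,\qquad \theta=\frac{m-1}{\lambda}\geq\frac43.$$
We have to satisfy the assumption of Lemma~\ref{l:konig} for $n$ and $m$ at the same time. The following preorder does the bookkeeping.

\begin{definition}
A \emph{basic vector} is a vector $\lambda[\pi]-[\pi']\in W$, where $\pi$ and $\pi'$ are partitions of the same non-empty compact subset of $S$ into at most $n$ and at most $m$ sets, respectively. We write $x\preceq y$ if $y-x$ is a linear combination of basic vectors with non-negative rational coefficients.
\end{definition}

Such inequalities can be added and multiplied by non-negative rationals. Our aim is to prove $[C]\preceq0$.

\begin{lemma}\label{l:order}
Let $K,K_0,\dots,K_k\subseteq S$ be compact. Then
\begin{enumerate}[(a)]
\item $0\preceq[K]$,
\item $[K]\preceq\lambda([P]+[K\setminus P])$ for every Borel set $P\subseteq K$,
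\item $[P]\preceq\lambda[K]$ for every relatively open set $P\subseteq K$,
\item $[K_0\cup\dots\cup K_k]\preceq\lambda^{2k}([K_0]+\dots+[K_k])$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) take $\pi=\pi'=\{K\}$. For (b) take $\pi=\{P,K\setminus P\}$ and $\pi'=\{K\}$. For (c) interchange these two partitions and apply (a) to $K\setminus P$. Finally, (a)--(c) give
$$[K_0\cup K_1]\preceq\lambda([K_0]+[K_1\setminus K_0])\preceq\lambda^2([K_0]+[K_1]),$$
and (d) follows by induction.
\end{proof}

Let $c=(k+1)\lambda^{2k+4}$, and choose $N$ with $\theta^N\geq2c$. Let $X$ be the $q$-tower with $q=(m-1)^N$. For $P\subseteq L$ and $0\leq j\leq N$ put
$$P^{(j)}=\bigcup\{\beta^iP:0\leq i<(m-1)^j\}.$$
By Lemma~\ref{l:tower}(1), for $j<N$ the set $P^{(j+1)}$ is a disjoint union of $m-1$ congruent copies of $P^{(j)}$. The next two lemmas bound $[X]$ from opposite sides.

\begin{lemma}\label{l:lower}
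We have $2^t[C]\preceq\lambda[X]$ for every $t\in\N$.
\end{lemma}

\begin{proof}
Compare the trivial partition of the compact set $L_t^{(j+1)}$ with its partition into $m-1$ copies of $L_t^{(j)}$. This gives $\theta[L_t^{(j)}]\preceq[L_t^{(j+1)}]$. Each set $\tau_i(F_i\cap M_t)$ is open in $L_{t+1}$, so Lemma~\ref{l:order} yields
$$2c[L_t]\preceq\theta^N[L_t]\preceq[M_t]\preceq\lambda^{2k}\sum_{i=0}^k[F_i\cap M_t]\preceq c[L_{t+1}].$$
As $[L_0]=[C]$ and $L_t$ is open in $X$, we obtain $2^t[C]\preceq[L_t]\preceq\lambda[X]$.
\end{proof}

\begin{lemma}\label{l:upper}
There is a positive rational $c'$ such that $[X]\preceq c'[C]$.
\end{lemma}

\begin{proof}
The set $L^{(j+1)}\cup C$ is compact. Let $\pi=\{L^{(j+1)},C\}$, and let $\pi'$ consist of $C$ and the $m-1$ copies of $L^{(j)}$. Then
$$(m-1)[L^{(j)}]+[C]\preceq\lambda\big([L^{(j+1)}]+[C]\big),$$
so $\theta[L^{(j)}]\preceq[L^{(j+1)}]+[C]$. Iterating, we get
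\begin{equation}\label{e:grow}
\theta^N[L]\preceq[M]+N\theta^N[C].
\end{equation}
By Lemma~\ref{l:tower}, the sets $(F_i\cap M)\cup C$ are compact and the sets $\tau_i(F_i\cap M)$ are open in $X$. Applying parts (c), (d), (b) and (c) of Lemma~\ref{l:order} in this order gives
\begin{equation}\label{e:cut}
\begin{split}
[M]&\preceq\lambda[M\cup C]\preceq\lambda^{2k+1}\sum_{i=0}^k[(F_i\cap M)\cup C]\\
&\preceq\lambda^{2k+2}\sum_{i=0}^k\big([F_i\cap M]+[C]\big)\preceq(k+1)\lambda^{2k+2}\big(\lambda[X]+[C]\big).
\end{split}
\end{equation}
Moreover, $[X]\preceq\lambda([L]+[C])$. Combining this with \eqref{e:grow} and \eqref{e:cut}, we find a positive rational $c''$ such that $\theta^N[X]\preceq c[X]+c''[C]$. Take $c'=c''/(\theta^N-c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $t$ with $2^t>\lambda c'$. Lemmas~\ref{l:lower} and~\ref{l:upper} give $[C]\preceq0$. On the other hand, $(\lambda-1)[C]$ is a basic vector. Hence a non-trivial combination of basic vectors with non-negative rational coefficients vanishes. Clearing denominators, we obtain a non-empty finite family of non-empty compact sets $K_\alpha\subseteq S$, with partitions $\pi_\alpha$ and $\pi'_\alpha$ into at most $n$ and at most $m$ sets, such that
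$$m\sum_\alpha[\pi_\alpha]=n\sum_\alpha[\pi'_\alpha].$$
Let the sets $A_i$ be the members of all the partitions $\pi_\alpha$, with repetitions, and let $E$ be the sum of $n$ copies of each $K_\alpha$. If we partition the summands of $E$ by the $\pi_\alpha$, the total is $n\sum_i[A_i]$. If we use the $\pi'_\alpha$, it is $m\sum_i[A_i]$. By Lemma~\ref{l:konig}, $\bigoplus_iA_i$ is both an $n$th and an $m$th part of $E$. By Remark~\ref{r:sum}, $E$ is congruent to a subset of a Euclidean space.
\end{proof}

\section{The planar case}\label{s:plane}

Sums of sets are not available in the plane. Instead, we make $E$ invariant under a finite group of rotations, and we use linear independence over $\Q$ in place of orthogonality.

Identify $\R^2$ with $\CC$. Let $D\subseteq G'\subseteq G$ be the groups of $19$th, $57$th and $114$th roots of unity. The field $\Lambda=\Q(D)$ has degree $18$, and the roots of unity in it form the group $\pm D$. In particular, $\eta=e^{2\pi i/3}\notin\Lambda$, and $\Lambda'=\Q(G)$ equals $\Lambda\oplus\eta\Lambda$. Fix a transcendental $\omega$ with $|\omega|=1$, and let
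$$R=\Lambda[\omega,\omega^{-1}],\qquad R'=\Lambda'[\omega,\omega^{-1}]=R\oplus\eta R.$$
Every element of $R'$ has a unique expansion as a Laurent polynomial in $\omega$.

\begin{definition}
An isometry $\gamma(z)=u\omega^kz+v$ with $u\in G$, $k\in\Z$ and $v\in R'$ is \emph{forbidden} if $u\neq1$ or $v\notin R$. We enumerate the forbidden isometries as $\gamma_\ell$ $(\ell\geq2)$.
\end{definition}

We will construct a limit set $C$ that is disjoint from all its forbidden images. For each $\gamma_\ell$ we reserve a set of times. Let $N_\ell$ be the set of integers congruent modulo $6^{\ell+1}$ to some $\sum_{i=0}^\ell x_i6^i$ with $x_0,\dots,x_{\ell-1}\in\{2,4,5\}$ and $x_\ell\in\{0,1,3\}$. The sets $N_\ell$ $(\ell\geq2)$ are pairwise disjoint, and their union contains at most $9$ of any $36$ consecutive integers. The differences within either digit set give all residues modulo $6$. Choosing the digits one after another, we see that
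\begin{equation}\label{e:diff}
N_\ell-N_\ell=\Z.
\end{equation}

Fix $\ell$ for the moment. Write $\gamma_\ell(z)=u\omega^kz+v$ and $d=6^{\ell+1}$. Choose an integer $J$ larger than $|k|$ and than the absolute values of the exponents occurring in $v$. Choose a multiple $L=L_\ell$ of $d$ with $L\geq2J+d$. Put $y=1/2$ if $u=1$, and $y=0$ otherwise.

\begin{lemma}\label{l:char}
There is a continuous homomorphism $\chi\colon\CC\to\R/\Z$ such that, with
$$\rho_\ell(z)=\max\left\{\left\|\chi(z)-\tfrac14\right\|,\ \left\|\chi(uz)+y+\tfrac14\right\|\right\},$$
the following hold.
\begin{enumerate}[(a)]
\item For all $z\in\CC$ and $e\in\{0,-L\}$, each of $D$ and $-D$ contains an $a$ with $\rho_\ell(z+a\omega^e)<1/5$.
\item If $a\in\pm D$ and $0<j<L$, then $\|\chi(a\omega^{-j})\|$ and $\|\chi(ua\omega^{-j})\|$ are less than $1/(100L)$.
\item If $J\leq j<J+d$, then $\|\chi(\omega^{-j}v)-y\|<1/100$.
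\end{enumerate}
\end{lemma}

\begin{proof}
First we choose an additive map $\psi\colon\Lambda'\to\R/\Z$. If $u=\pm1$, let $\psi$ take the values $0,1/3,2/3$ on three elements of $D$. In this case the two terms defining $\rho_\ell$ are equal.

If $u\neq\pm1$, there are nine elements $a\in D$ for which the eighteen numbers $a,ua$ are linearly independent over $\Q$. Indeed, if $u\notin\Lambda$, any nine will do, and if $u=\pm\zeta$ with $\zeta\in D\setminus\{1\}$, we take $1,\zeta^2,\dots,\zeta^{16}$. Choose $\psi$ so that $(\psi(a),\psi(ua))$ takes all values in $\{0,1/3,2/3\}^2$.

Define $\varphi(\sum_ec_e\omega^e)=\psi(c_0)+\psi(c_{-L})$ on $R'$. For $J\leq j<J+d$ the exponents of $\omega^{-j}v$ lie strictly between $-L$ and $0$. So if $u\neq1$, then $\varphi(\omega^{-j}v)=0=y$. If $u=1$, then $v\notin R$, and the numbers $\omega^{-j}v$ are linearly independent over $\Q$ modulo $R$. In this case we keep $\varphi$ only on $R$, and extend it so that $\varphi(\omega^{-j}v)=y$ for these $j$.

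By Kronecker's theorem, choose $\chi$ very close to $\varphi$ on the finitely many numbers $a\omega^e$, $ua\omega^e$ $(a\in\pm D,\ -L\leq e\leq0)$ and $\omega^{-j}v$ $(J\leq j<J+d)$. Then (b) and (c) hold. The set $\{0,1/3,2/3\}$ is symmetric in $\R/\Z$ and every point is within $1/6$ of it, so (a) holds as well.
\end{proof}

\begin{definition}
A \emph{step} from $(z,t)\in\CC\times\Z$ with \emph{digit} $a\in\pm D$ leads either \emph{up} to $(z',t+1)$ with $z'=\omega z+a$, or \emph{down} to $(z',t-1)$ with $z'=\omega^{-1}(z-a)$. The second coordinate is the \emph{level}, and the \emph{index} of a step is the larger of its two levels. A step is \emph{legal} if
\begin{enumerate}[(i)]
\item its index lies in some $N_\ell$, it goes up, and $\rho_\ell(z')<1/5$; or
\item its index lies in some $N_\ell$, it goes down, and $\rho_\ell(\omega^{1-L_\ell}z')<1/5$; or
\item its index lies in no $N_\ell$, and $|z'|<\max\{|z|-1/2,\,3\}$.
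\end{enumerate}
A \emph{walk} of length $T$ is a sequence $(z_i,t_i)_{i=0}^T$ with $|z_0|\leq30$ and $t_0=0$ that consists of some legal steps down followed by some legal steps up. Either part may be empty. Let $C$ be the set of all limits of endpoints $z_T$ of walks whose lengths tend to infinity.
\end{definition}

\begin{remark}\label{r:legal}
From every $(z,t)$, in either direction, there is a legal step with digit in $D$ and a legal step with digit in $-D$. In cases (i) and (ii) this is Lemma~\ref{l:char}(a). In case (iii) any digit works if $|z|<2$. If $|z|\geq2$, we make the translation point within angle $\pi/19$ of the direction towards the origin. For a fixed level, direction and digit, legality is an open condition on $z$.
\end{remark}

\begin{lemma}\label{l:limit}
The endpoint of every walk of length at least $216$ has modulus at most $30$. The set $C$ is non-empty, compact and totally disconnected, and $\gamma(C)\cap C=\emptyset$ for every forbidden $\gamma$.
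\end{lemma}

\begin{proof}
Of any $s$ consecutive steps of a walk, at most $s/4+18$ have index in $\bigcup_\ell N_\ell$, and each of these increases the modulus by at most $1$. Let $i$ be the last time at which $|z_i|<3$, or let $i=0$ if there is no such time. All later steps of type (iii) decrease the modulus by at least $1/2$. Hence
$$|z_T|\leq|z_i|+27-(T-i)/8.$$
This proves the first claim, and it follows that $C$ is non-empty and compact.

Fix $\ell$ and use the notation of Lemma~\ref{l:char}. We claim that if a walk of length at least $2L$ ends at $(z,t)$, then
\begin{equation}\label{e:reg}
\rho_\ell(\omega^{-j}z)<0.22\qquad\text{whenever }0\leq j<L\text{ and }t-j\in N_\ell.
\end{equation}
Put $s=t-j$ and $w_i=\omega^{s-t_i}z_i$. The walk visits more than $L$ levels, so there is a last step at which its level enters $[s,s+L-1]$. This is a step up with index $s$ or a step down with index $s+L$. Both indices lie in $N_\ell$, so $\rho_\ell(w_i)<1/5$ right after this step. Fewer than $2L$ steps remain, and each of them changes $w_i$ by $\pm a\omega^{-j'}$ with $a\in\pm D$ and $0<j'<L$. Now \eqref{e:reg} follows from Lemma~\ref{l:char}(b).

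Let $(z,t)$ and $(z',t')$ be the ends of two such walks. By \eqref{e:diff} and periodicity, there is a $j\in[J,J+d)$ with $t'-j\in N_\ell$ and $t-(j-k)\in N_\ell$. Both $j$ and $j-k$ lie in $[0,L)$. By \eqref{e:reg} and Lemma~\ref{l:char}(c), the value $\chi(\omega^{-j}z')$ is within $0.22$ of $1/4$, while
$$\chi(\omega^{-j}\gamma_\ell(z))=\chi(u\omega^{-(j-k)}z)+\chi(\omega^{-j}v)$$
is within $0.23$ of $-1/4$. Thus $\|\chi(\omega^{-j}(z'-\gamma_\ell(z)))\|\geq0.05$. Since $\chi$ is continuous, $|z'-\gamma_\ell(z)|$ has a positive lower bound depending only on $\ell$. Therefore $\gamma_\ell(C)\cap C=\emptyset$.

Finally, suppose that $Q\subseteq C$ is a continuum with more than one point. Then $Q-\eta Q$ has non-empty interior, so it contains an element $v$ of the dense set $R'$. This is impossible, because $z\mapsto\eta z+v$ is forbidden.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plane}]
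Consider the infinite tree in which every vertex has one parent, one level below it, and two children, one level above it. Label the two edges to the children by $D$ and $-D$, and fix a vertex $o$ of level $0$. The path from $o$ to any vertex goes first down and then up.

By induction on the distance from $o$, we define continuous maps $f_x\colon C\to\CC$ for the vertices $x$ and locally constant maps $a_e\colon C\to\pm D$ for the edges $e$. We put $f_o(c)=\eta c$, and we require that
\begin{itemize}
\item $a_e$ takes its values in the label of $e$,
\item $f_{x'}=\omega f_x+a_e$ if $e$ joins $x$ to its child $x'$,
\item for each $c$, the values $f_x(c)$ along any path from $o$ form a walk.
\end{itemize}
This is possible by Remark~\ref{r:legal}, because every open cover of $C$ is refined by a finite partition into clopen sets.

We claim that the map
\begin{equation}\label{e:inj}
(g,x,c)\mapsto gf_x(c)\qquad(g\in G,\ x\text{ a vertex},\ c\in C)
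\end{equation}
is injective. If $x$ has level $t$, then $f_x(c)=\omega^t\eta c+p$ with $p\in R$. Here a step of index $s$ and digit $a$ contributes $\pm a\omega^{t-s}$ to $p$. The indices that are used exactly once correspond to the exponents $0,\dots,t-1$ if $t\geq0$, and to $t,\dots,-1$ if $t<0$. The coefficients of these powers have modulus $1$. Every other coefficient is zero or a difference of two elements of $\pm D$. Such a difference does not have modulus $1$, as $\pm D$ contains no primitive sixth root of unity. Hence $p$ determines $t$.

Suppose that $uf_x(c)=f_{x'}(c')$ with $u\in G$. With the obvious notation,
$$c'=u\omega^{t-t'}c+\eta^{-1}\omega^{-t'}(up-p').$$
By Lemma~\ref{l:limit} this isometry is not forbidden. So $u=1$ and $p-p'\in R\cap\eta R=\{0\}$. It follows that $t=t'$ and $c=c'$. If $x\neq x'$, compute $f_x(c)$ and $f_{x'}(c)$ starting from the nearest common ancestor of $x$ and $x'$. Their difference is a polynomial in $\omega$ over $\Lambda$ whose leading coefficient is, up to sign, the difference of an element of $D$ and an element of $-D$. It is therefore non-zero, a contradiction. This proves the claim.

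Let $E$ be the range of \eqref{e:inj}. Each $f_x(C)$ is compact, and only finitely many vertices lie within a given distance of $o$. If the distance of $x_i$ from $o$ tends to infinity, then any sequence $f_{x_i}(c_i)$ is bounded and has all its limit points in $C$. As $G\cdot C=G\cdot f_o(C)\subseteq E$, the set $E$ is compact. Define the $\sigma$-compact set
$$A=\{a_e(c)^{-1}f_x(c):c\in C,\ e\text{ joins }x\text{ to one of its children}\}.$$
For fixed $x$ and $c$, the two digits involved lie in different cosets of $G'$ in $G$. Since \eqref{e:inj} is injective, the $57$ sets $gA$ $(g\in G')$ partition $E$.

The isometry $\sigma(z)=\omega z+1$ maps $a_e(c)^{-1}f_x(c)$ to $a_e(c)^{-1}f_{x'}(c)$, where $x'$ is the upper end of $e$. Every vertex is the upper end of exactly one edge. Hence the $114$ sets $g\sigma(A)$ $(g\in G)$ also partition $E$.
\end{proof}

\section{Infinitely many partitions}\label{s:all}

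Let $Y$ be the group of $2$-adic integers with the metric $|x-y|_2$, so that $\N\subseteq Y$ and $\diam Y=1$. Put $\N^c=Y\setminus\N$. Let $Y_\varepsilon$ denote $Y$ with its metric multiplied by the \emph{scale} $\varepsilon$. Products of the spaces $Y_\varepsilon$ carry the maximum metric. Fix an integer $r$ with
\begin{equation}\label{e:r}
49^2\cdot2^r\leq3^{r-1},
\end{equation}
and put $s=r+4$. First we construct an ultrametric version of the tower.

We define finite products $Z_t$ of scaled copies of $Y$. Let $Z_0=Y\times Y$. Given $Z_t$, choose a factor of the largest scale and split $Z_t$ into two \emph{halves} by the parity of that coordinate. Both halves are congruent to the product $Z_t'$ in which this scale is halved. Put
$$Z_{t+1}=Z_t'\times(Y_{2^{-t}})^s.$$
Then $\diam Z_t\geq2^{-t}$, and the diameters are non-increasing. They tend to $0$, because for each $\varepsilon>0$ only finitely many factors of scale at least $\varepsilon$ are ever introduced.

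Split $\N$ into consecutive finite intervals $I_0,I_1,\dots$, and put $h_t=2^{-k}$ for $t\in I_k$. Let $x_t$ be integers that increase by one along each $I_k$, starting from $0$ if $k=0$ and from $2^{k-1}$ if $k\geq1$. We choose the lengths of the intervals successively so that $x_t$ is divisible by $2^k$ at the last element of $I_k$, and so that $\diam Z_t\leq2^{-k-1}$ for all $t$ beyond $I_k$. Thus $\diam Z_t\leq h_t$ for every $t$.

\begin{definition}
For $0\leq j\leq s$ let $U_j$ be the disjoint union of the \emph{clusters} $Z_t\times(Y_{2^{-t}})^j$ $(t\in\N)$, and let $C$ be a further copy of $Y$. A point $p$ of the $t$th cluster has position $x(p)=x_t$ and height $h(p)=h_t$. A point $p\in C$ has position $x(p)=p$ and height $h(p)=0$. Points of the same cluster keep their distance. Any other two points $p,p'\in U_j\cup C$ have distance
$$\max\{|x(p)-x(p')|_2,\ h(p),\ h(p')\}.$$
\end{definition}

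Since the $t$th cluster has diameter at most $h_t$, and $h_t\to0$, the space $U_j\cup C$ is a compact ultrametric space of diameter $1$. As sets, $U_{j+1}=U_j\times Y$. For $P\subseteq U_j$ and $B\subseteq Y$ we always give $P\times B$ the metric of $U_{j+1}$. Translations of the last coordinate are isometries of $U_{j+1}$, and $P\times\{0\}$ is congruent to $P$.

Let $O_1\subseteq U_0$ be the union of the clusters for which $t$ is the last element of some $I_k$, and let $O_2=U_0\setminus O_1$. Split $O_a$ into $O_{a1}$ and $O_{a2}$ by taking the two halves of each cluster. If $O$ is one of $U_0$, $O_a$, $O_{ab}$, then $(O\times Y^j)\cup C$ is compact.

\begin{lemma}\label{l:shift}
Each of the four sets $O_{ab}\times Y^s$ is congruent to a subset of $U_0$.
\end{lemma}

\begin{proof}
Map the part of the set in the $t$th cluster isometrically onto $Z_{t+1}$. We only need to check distances between different clusters. If $a=2$, then all positions increase by one and the heights do not change. Let $a=1$, and let $t,t'$ be the last elements of $I_k,I_{k'}$, where $k<k'$. The original distance is $2^{-k}$, since $2^k$ divides $x_t-x_{t'}$. The new distance is $\max\{|2^k-2^{k'}|_2,\,2^{-k-1}\}=2^{-k}$.
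\end{proof}

\begin{definition}
A \emph{list} is an element of $W$ with non-negative integer coefficients. Its \emph{size} is the sum of its coefficients, and lists are compared coefficientwise.

For lists $\bP,\bQ$ we write $\bP\to\bQ$ if there are finitely many compact ultrametric spaces $K_\alpha$ of diameter at most $1$, a list $\bA$, and lists $\bD_n\leq(n-3)\bQ$ $(n\geq3)$ with the following property. For every $n\geq3$ and every list $\bR\leq(n-3)\bP$, the spaces $K_\alpha$ have partitions $\pi_\alpha$ into at most $n$ sets such that
\begin{equation}\label{e:arrow}
\sum_\alpha[\pi_\alpha]=n\bA-\bD_n+\bR.
\end{equation}
\end{definition}

Thus the spaces can supply extra copies of the members of $\bP$, at the price of a deficit $\bD_n$ in the members of $\bQ$.

\begin{remark}\label{r:rules}
Relations $\bP\to\bQ$ can be added, and they remain true if we decrease $\bP$ or increase $\bQ$. Moreover,
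$$\bP\to\bQ+\bQ'\quad\text{and}\quad\bQ\to\bQ''\qquad\text{imply}\qquad\bP\to\bQ''+\bQ'.$$
To see this, write the deficit of the first relation as $\bR_n+\bR_n'$ with lists $\bR_n\leq(n-3)\bQ$ and $\bR_n'\leq(n-3)\bQ'$, and let the spaces of the second relation supply $\bR_n$.
\end{remark}

\begin{lemma}\label{l:absorb}
Let $O\in\{U_0,O_1,O_2\}$ and $j<s$, and let $P\subseteq O\times Y^j$ be a non-empty Borel set. Put $T=P\times\N$ and $F=(O\times Y^{j+1})\setminus T$. Then
$$3[P]\to[F]+[T]+[C].$$
Also $3[C]\to[Y\times\N]+[Y\times\N^c]$, where the last two sets are subsets of $Z_0$.
\end{lemma}

\begin{proof}
Take three copies of $(O\times Y^{j+1})\cup C$. For any $0\leq i\leq n-3$, each of them can be partitioned into
$$C,\quad F,\quad P\times(i+\N),\quad P\times\{0\},\ \dots,\ P\times\{i-1\}.$$
The third set is congruent to $T$. So \eqref{e:arrow} holds with $\bA=[F]+[T]+[C]$ and $\bD_n=(n-3)\bA$. For the second statement use three copies of $Y\times Y$ in the same way.
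\end{proof}

\begin{lemma}\label{l:split}
Let $(O,O',O'')$ be $(U_0,O_1,O_2)$ or $(O_a,O_{a1},O_{a2})$, and let $j\leq s-2$. There is a list $\bQ$ of size $49$ such that $[P]\to\bQ$ for every non-empty Borel set $P\subseteq O\times Y^j$. Each member of $\bQ$ is congruent to $C$, to a subset of $O'\times Y^{j+2}$, or to a subset of $O''\times Y^{j+2}$.
\end{lemma}

\begin{proof}
Let $V,V',V''$ be the products of $O,O',O''$ with $Y^{j+1}$. We start with the three spaces of Lemma~\ref{l:absorb}. Their deficit is exactly $(n-3)([F]+[T]+[C])$, where $\{F,T\}$ is a partition of $V$. We add three copies of each of the following compact spaces, listed with their standard partitions:
\begin{align*}
V\cup C&:\quad\{V',\ V'',\ C\},\\
(V\times Y)\cup C&:\quad\{V'\times Y,\ V''\times Y,\ C\},\\
(V'\times Y)\cup C&:\quad\{V'\times\N,\ V'\times\N^c,\ C\},\\
(V''\times Y)\cup C&:\quad\{V''\times\N,\ V''\times\N^c,\ C\}.
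\end{align*}
Let $\bB$ be the list of these twelve sets. It does not depend on $P$.

Given $n\geq3$, we change some of the standard partitions in order to produce $n-3$ copies of both $F$ and $T$. We partition $\min\{n-3,3\}$ copies of $V\cup C$ as $\{F,T,C\}$. If $n\geq7$, we also partition each copy of $(V\times Y)\cup C$ into
$$C,\quad V'\times\N^c,\quad V''\times\N^c,\quad V'\times(i+\N),\quad V''\times(i+\N)$$
and the sets $F\times\{l\}$, $T\times\{l\}$ $(0\leq l<i)$. Here the three values of $i$ satisfy $5+2i\leq n$ and have sum $n-6$. This is possible, as $3\lfloor(n-5)/2\rfloor\geq n-6$.

The twelve new spaces now contribute $(n-3)([F]+[T])+\bB_n$, where $\bB_n$ is a list with $\bB_3=3\bB$, $\bB_n\leq3\bB$ for $n\leq6$, and $\bB_n\leq6\bB$ for $n\geq7$. Hence $0\leq n\bB-\bB_n\leq4(n-3)\bB$ for all $n\geq3$. For all fifteen spaces together, \eqref{e:arrow} holds with
$$\bA=[F]+[T]+[C]+\bB,\qquad\bD_n=(n-3)[C]+n\bB-\bB_n.$$
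So $\bQ=[C]+4\bB$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
Apply Lemma~\ref{l:split} with $O=U_0$ and $j=r$. Then apply it with $O=O_a$ and $j=r+2$ to each resulting member other than $C$. We obtain a list $\bQ_0$ of size at most $49^2$ such that $[P]\to\bQ_0$ for every non-empty Borel set $P\subseteq U_r$. Every member of $\bQ_0$ is congruent to a subset of $U_0$, by Lemma~\ref{l:shift} and because $C$ is congruent to a subset of $Z_0$.

Now let $P\subseteq U_0$ be any non-empty Borel set, and apply Lemma~\ref{l:absorb} in $r$ rounds, starting from $3^r[P]$. The $i$th round produces $2^i$ subsets of $U_i$, each with multiplicity $3^{r-i}$, and $2^{i-1}3^{r-i}$ new copies of $C$. In total there are $3^r-2^r$ copies of $C$. By Remark~\ref{r:rules} we get $3^r[P]\to2^r\bQ_0+3^r[C]$. The second statement of Lemma~\ref{l:absorb} then gives
\begin{equation}\label{e:loop}
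3^r[P]\to\bQ,\qquad\text{where }\bQ=2^r\bQ_0+3^{r-1}\big([Y\times\N]+[Y\times\N^c]\big).
\end{equation}
The list $\bQ$ does not depend on $P$, its members are congruent to subsets of $U_0$, and its size is at most $3^r$ by \eqref{e:r}. Summing \eqref{e:loop} over the members $P$ of $\bQ$, with multiplicity, we obtain
$$3^r\bQ\to3^r\bQ.$$

Let $K_\alpha$, $\bA=\sum_i[A_i]$ and $\bD_n$ witness this relation. The family of spaces is non-empty, since $\bQ\neq0$. For every $n\geq3$ we may take $\bR=\bD_n$ in \eqref{e:arrow}, which gives partitions into at most $n$ sets with $\sum_\alpha[\pi_\alpha]=n\bA$. By Lemma~\ref{l:konig} and Remark~\ref{r:sum}, the set $\bigoplus_iA_i$ is an $n$th part of the compact ultrametric space $\bigoplus_\alpha K_\alpha$ for every $n\geq3$.
\end{proof}

\begin{remark}
We do not know whether $n=2$ can be included in Theorem~\ref{t:all}, or whether a half of a compact planar set can be congruent to a third of it.
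\end{remark}

\end{document}
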